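\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{ques}[thrm]{Question}
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kl}{\underline{\kappa}}
\newcommand{\ku}{\overline{\kappa}}
\newcommand{\lt}[1]{\mathtt{#1}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Numerical Dimensions of Line Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twisted sections and perturbed volumes of a pseudo-effective divisor $L$ were expected to grow like $m^{\nu(L)}$, where $\nu(L)$ is defined by positive products. We determine exactly which growth exponents occur when $L$ is Cartier. We also prove that none of the standard numerical dimensions can be computed by an algorithm.
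\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety, $L$ a pseudo-effective divisor, and $A$ a sufficiently ample divisor. When $L$ is nef, the growth of $h^0(X,\lfloor mL\rfloor+A)$ can be read off from the intersection numbers of $L$. One would like such a description for every $L$. The natural candidate for the exponent is the numerical dimension of \cite{BDPP},
\[
\nu(L):=\max\{k\in\Z_{\geq0}\mid\langle L^k\rangle\neq0\}.
\]
\cite{Leh} Theorem 1.1 asserts that seven definitions of the numerical dimension agree. These include (1) the growth rate of twisted sections, introduced in \cite{Nak}, (2) the growth rate of perturbed volumes, and (5) the number $\nu(L)$.

This assertion is not correct as stated. \cite{Eck} noticed a gap in the proof, and \cite{Les} found a divisor with $\nu=1$ whose twisted sections grow like $m^{3/2}$. \cite{CP} shows that the discrepancy can be arbitrarily large, and \cite{FLT} shows that the exponent can oscillate. The set of possible exponents is studied in \cite{Yan}. The counterexamples in these papers are all $\R$-divisors with irrational classes.

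Our goal is to find the sharp replacement for the equalities $(1)=(2)=(5)$ for line bundles. For a pseudo-effective Cartier divisor $L$ and a fixed sufficiently ample $A$, set
\[
\kl(L):=\liminf_{m\to\infty}\frac{\log h^0(X,mL+A)}{\log m},\qquad
\ku(L):=\limsup_{m\to\infty}\frac{\log h^0(X,mL+A)}{\log m}.
\]
Define $\kl_{\vol}(L)$ and $\ku_{\vol}(L)$ in the same way using $\vol(mL+A)$. The numbers $\ku$ and $\kl_{\vol}$ are the real-valued forms of (1) and (2), denoted $\kappa_\sigma^{\R}$ and $\nu_{\vol}^{\R}$ in \cite{Les}. A real number is \emph{liminf-computable} (resp.~\emph{limsup-computable}) if it is the lower (resp.~upper) limit of a computable sequence of rational numbers.

\begin{thrm}\label{main}
Fix an integer $\nu\geq1$.
\begin{enumerate}
\item Let $L$ be a pseudo-effective Cartier divisor with $\nu(L)=\nu$. Then $\kl(L)$ and $\kl_{\vol}(L)$ are liminf-computable, $\ku(L)$ and $\ku_{\vol}(L)$ are limsup-computable, and all four are at least $\nu$.
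\item Conversely, suppose that $\nu<\alpha\leq\beta$, where $\alpha$ is liminf-computable and $\beta$ is limsup-computable. There is a pseudo-effective Cartier divisor $L$ on a smooth projective variety such that, for every sufficiently ample $A$,
\[
\nu(L)=\nu,\qquad\kl(L)=\kl_{\vol}(L)=\alpha,\qquad\ku(L)=\ku_{\vol}(L)=\beta.
\]
Moreover the positive part $P_\sigma(L)$ of its divisorial Zariski decomposition is nef.
\end{enumerate}
\end{thrm}

When $\nu(L)=0$ all four exponents vanish, and the exponent $\nu$ is attained by a hyperplane in $\PP^\nu$. We therefore obtain a complete list of values.

\begin{cor}\label{values}
As $L$ ranges over all pseudo-effective Cartier divisors with $\nu(L)=\nu\geq1$:
\begin{itemize}
\item the values of $\ku$, and of $\ku_{\vol}$, are exactly the limsup-computable numbers in $[\nu,\infty)$;
\item the values of $\kl$, and of $\kl_{\vol}$, are exactly the liminf-computable numbers in $[\nu,\infty)$;
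\item the numbers $\alpha$ for which $h^0(X,mL+A)=m^{\alpha+o(1)}$ occurs are exactly the limits in $[\nu,\infty)$ of computable sequences of rational numbers.
\end{itemize}
\end{cor}

For example, a line bundle with $\nu=1$ can have as its exponent any real algebraic number greater than $1$, or $\pi$, or a number that is not computable. The dimensions of our examples are large and we have not tried to reduce them. One case of the joint behavior of the three invariants remains open, namely $\nu=\kl<\ku$; see Question \ref{edge}.

\subsection{Intuitive Description}

As in \cite{Cut}, a split projective bundle turns a rational slice of a pseudo-effective cone into a single Cartier divisor. We look for a rational slice that meets the cone in one irrational ray, and we want to control that ray.

We use a Calabi--Yau variety on which a reflection group acts by pseudo-automorphisms, in the spirit of \cite{CO} and \cite{Yan}. The group preserves a space of $2\times2$ matrices, and a subgroup acts on it through two Fuchsian representations. As in \cite{Mes}, its limit set is the graph of an increasing map $F$ between subsets of $\PP^1(\R)$. If $h$ is a decreasing M\"obius map, a solution of $F(x)=h(x)$ gives a ray where a slice of the pseudo-effective cone touches a round cone from the outside. This is a form of the convex description of monotone maps in \cite{Fit}. The round cone is supplied by an abelian surface.

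We choose the representations so that the expansion of $x$ records the run of a machine. Sections are counted by moving divisors into the ample cone, as in \cite{Les} and \cite{FLT}. The resulting exponent is an affine function of the frequency with which the machine prints the digit $1$. A related use of finite transducers, for the Post correspondence problem in free groups, appears in \cite{Car}.

\subsection{Computing the Numerical Dimension}

Algorithmic questions about positivity of line bundles are discussed in \cite{Yas}. Our construction shows that bigness is undecidable. Below, line bundles are given as integer combinations of a fixed list of divisors.

\begin{thrm}\label{undecidable}
There is a smooth projective variety $Y$ with the following property. No algorithm decides, given line bundles $M_0,M_1,M_2$ on $Y$ such that $\OO(1)$ is pseudo-effective on $\PP_Y(M_0\oplus M_1\oplus M_2)$, whether $\OO(1)$ is big.

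Consequently none of the seven quantities in \cite{Leh} Theorem 1.1 is computable for Cartier divisors. It is also undecidable whether the quantities (1), (2) and (5) agree.
\end{thrm}

\subsection{Organization}

Section \ref{prelim} proves Theorem \ref{main} (1). Section \ref{reflection} constructs the Calabi--Yau varieties, and Section \ref{machines} encodes a machine by two Fuchsian representations. Section \ref{ray} combines the two. The proof of Theorem \ref{main} is completed in Section \ref{numdim}, and Theorem \ref{undecidable} is proved in Section \ref{undecsection}.

\section{Preliminaries}\label{prelim}

We work over $\mathbb{C}$ and write line bundles additively. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Norms of vectors are denoted $|\cdot|$ and operator norms $\|\cdot\|$.

\subsection{Growth Exponents}

\cite{CP} Lemma 3.3 and Proposition 3.1 show that for pseudo-effective $L$ and sufficiently ample $A$
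\begin{equation}\label{cp}
h^0(X,mL+A)\leq\vol(mL+2A),\qquad\nu(L)\leq\kl(L)\leq\kl_{\vol}(L).
\end{equation}
The lower bound by $\nu(L)$ comes from \cite{Leh}. By homogeneity, the order of magnitude of $\vol(mL+A)$ does not depend on the ample divisor $A$.

Suppose that $\nu(L)=0$, so that $L\equiv N:=N_\sigma(L)$. Then $P_\sigma(mN+A)=A+N_m$ with $0\leq N_m\leq mN$. If the $N_m$ were unbounded, a limit of $N_m/|N_m|$ would be a non-zero effective divisor supported on $N$ whose class is movable. This is impossible by \cite{Nak} Proposition III.1.10. So $\vol(mL+A)$ is bounded and all four exponents vanish.

\begin{proof}[Proof of Theorem \ref{main} (1)]
The lower bound is \eqref{cp}. The data $X,L,A$ are defined over a finitely generated field, so the sequence $h^0(X,mL+A)$ can be computed using Gr\"obner bases. This settles $\kl$ and $\ku$.

For the volume, let $n=\dim X$ and choose a very ample $H$ such that $B=K_X+(n+1)H$ is very ample. If $D$ is big and Cartier, then $\OO_X(D+B)\otimes\mathcal{J}(\|D\|)$ is globally generated and every section of $kD$ vanishes along $\mathcal{J}(\|D\|)^k$; see \cite{Laz} Sections 11.1 and 11.2. Resolving this ideal gives
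\[
\vol(D)\leq(D+B)^{[n]}\leq\vol(D+B),
\]
where $(D+B)^{[n]}$ counts the points outside the base locus on $n$ general members of $|D+B|$. This integer is computable by taking members with indeterminate coefficients. Thus $\vol(mL+A)$ is comparable to a computable sequence.
\end{proof}

\subsection{Computable Sequences}

The next lemma is known; see \cite{DJS}. We recall the argument.

\begin{lem}\label{density}
Let $0<a\leq b<1$, with $a$ liminf-computable and $b$ limsup-computable. There is a computable binary sequence whose running averages have lower limit $a$ and upper limit $b$.
\end{lem}

\begin{proof}
We first find one computable rational sequence $(\lambda_k)$ with these two limits. If $a<b$, choose a rational number between them, truncate the sequence for $a$ from above and the sequence for $b$ from below at this number, and interleave. If $a=b$ is rational, use a constant sequence. If $a=b$ is irrational, both halves of its Dedekind cut are $\Sigma^0_2$ sets, and Shoenfield's limit lemma applies.

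We may assume $0<\lambda_k<1$. For each $k$ in turn, append ones or zeros, at least one digit in all, until the average reaches or crosses $\lambda_k$. The average moves monotonically during this step and ends within $1/k$ of $\lambda_k$.
\end{proof}

\subsection{Powers of an Elliptic Curve}

Fix an elliptic curve $E$. There is a homomorphism $Q\mapsto L_Q$ from the group $\Sym_r(\Z)$ of symmetric matrices to $\mathrm{Pic}(E^r)$ taking the identity $I$ to the product polarization. The class of $L_Q$ is pseudo-effective, or equivalently nef, exactly when $Q$ is positive semidefinite, and its numerical dimension is then the rank of $Q$. If $Q$ is positive definite then $h^0(L_Q)=\det Q$. Finally $g^*L_Q\equiv L_{g^TQg}$ for $g\in GL_r(\Z)$.

\section{Reflection Groups on Calabi--Yau Varieties}\label{reflection}

\begin{defn}
A symmetric matrix $\mathbf{a}=(a_{jl})$ indexed by a finite set $\Omega$ is \emph{admissible} if
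\begin{itemize}
\item $a_{jj}=-2$ and the other entries are non-negative even integers,
\item the graph with an edge for each positive entry is connected, and
\item $d_j:=\frac12\sum_{l\neq j}a_{jl}\geq3$ for every $j$.
\end{itemize}
It defines reflections $\sigma_j$ of $\R^\Omega$ by $(\sigma_jx)_l=x_l+a_{jl}x_j$.
\end{defn}

\begin{prop}\label{cy}
Let $\mathbf{a}$ be admissible. There is a smooth projective variety $Z$ with numerically independent basepoint free divisors $H_j$, $j\in\Omega$, whose sum is ample, such that $H(x):=\sum x_jH_j$ satisfies
\[
h^0(Z,H(\sigma_jx))=h^0(Z,H(x))\qquad\text{for all }x\in\Z^\Omega,\ j\in\Omega.
\]
The intersection numbers of the $H_j$ are invariant under the symmetries of $\mathbf{a}$.
\end{prop}

\begin{proof}
For each $j$ take a smooth quadric $\{q_j=0\}\subset\PP(V_j)$ of dimension $d_j$. In the product of these quadrics, impose $a_{jl}/2$ general bilinear equations on $V_j\times V_l$ for each pair $\{j,l\}$. Let $Z$ be the zero locus and $H_j$ the hyperplane classes. The claim on intersection numbers is clear.

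By Bertini's theorem $Z$ is smooth of codimension $n=\frac12\sum d_j$ in a variety of dimension $2n$. On the $j$th quadric, $\OO(-i)$ has no cohomology for $0<i<d_j$. Since the graph is connected, only the two end terms of the Koszul complex have cohomology, in degrees $0$ and $2n$. Hence $h^0(\OO_Z)=1$, so $Z$ is non-empty and connected.

Fix $j$. For $z\in Z$ let $K_z\subset V_j$ be the solution space of the $d_j$ equations involving $V_j$, the other coordinates of $z$ being held fixed. Let $U\subset Z$ be the open set where $\dim K_z=2$ and $q_j|_{K_z}\neq0$. For a fixed point $z$ of the product, the equations through $z$ induce $d_j$ arbitrary linear forms on the $(d_j+1)$-dimensional space $V_j/z_j$. They are dependent in codimension $2$. When they are independent they cut out a line through $z_j$, and this line lies on the quadric in codimension $2$. Thus for general equations $Z\setminus U$ has codimension at least $2$.

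Exchanging the two zeros of $q_j|_{K_z}$ defines an involution $\iota$ of $U$ which fixes $H_l$ for $l\neq j$. The $K_z$ form a rank two bundle $K$ on $U$ with $\det K=-\frac12\sum_{l\neq j}a_{jl}H_l$. The two zeros define surjections from $K$ to $\det K+H_j$ and to $\det K+\iota^*H_j$. Their product is a non-zero multiple of $q_j$ on every fiber, so $2\det K+H_j+\iota^*H_j$ is trivial. This says that $\iota^*H(x)\sim H(\sigma_jx)$ on $U$. Sections extend across $Z\setminus U$, which gives the equality of $h^0$.

It follows that the volume, the big cone and the pseudo-effective cone in $\R^\Omega$ are preserved by the $\sigma_j$. So is the largest linear subspace of the last cone, which is $\{x\mid H(x)\equiv0\}$. If it contains a vector with $x_j\neq0$, it contains the $j$th row of $\mathbf{a}$, and hence every row by connectedness. But the sum of the rows has positive coordinates $2d_l-2$, and so gives an ample class. This proves numerical independence.
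\end{proof}

Write $x\preceq x'$ if $H(x'-x)$ is pseudo-effective. This order is preserved by the reflections, and $0\preceq x\preceq x'$ implies $|x|\lesssim|x'|$.

\subsection{Growth Along Reduced Words}

Suppose now that $\Omega=\Lambda\times\{1,2\}$, that $a_{(i,1)(i,2)}=0$, and that all other off-diagonal entries are at least $4$. Let $\Gamma$ be the free product of groups of order two with generators $s_i$, $i\in\Lambda$. It acts on $\R^\Omega$ by $s_i=\sigma_{(i,1)}\sigma_{(i,2)}$.

We say that $x$ has \emph{type $i$} if its two coordinates over $i$ are non-positive, with sum $-c(x)<0$, and all its other coordinates are at least $2c(x)$.

\begin{lem}\label{words}
Fix $x_0\in\R^\Omega$ with positive coordinates.
\begin{enumerate}
\item If $w$ is a reduced word beginning with $s_i$, then $wx_0$ has type $i$ and $c(wx_0)\asymp|wx_0|\asymp\|w\|$.
\item If $x$ and $x'$ have different types, every coordinate of $x/c(x)+x'/c(x')$ is at least $1$.
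\item If $ww'$ is reduced, then $\|ww'\|\asymp\|w\|\,\|w'\|$.
\item Suppose that the $2\times2$ block of $\mathbf{a}$ joining $i$ to $i'$ has singular values $2\cosh\ell>2$ and $2$. An alternating word $w$ of length $k$ in $s_i,s_{i'}$ has $\|w\|\asymp e^{\ell k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x$ have type $i'\neq i$, or let $x=x_0$ with the convention $c(x_0)=0$. Its coordinates over $i$ are positive, with sum $C\geq4c(x)$. The map $s_i$ negates them, and adds to every other coordinate an amount between $4C$ and $C\max a_{jl}$. So $s_ix$ has type $i$ and $c(s_ix)=C$. As $c$ grows by a factor of at least $4$ with each letter, summing a geometric series gives $|wx_0|\lesssim c(wx_0)$. For all small $x$ we have $-x_0\preceq x\preceq x_0$, and applying $w$ gives $\|w\|\lesssim|wx_0|$.

(2) is immediate from the definition.

(3) We may assume both words are non-empty. Apply (2) to $w^{-1}x_0$ and $w'x_0$, and then apply $w$. For a constant $C$ we get
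\[
0\preceq wx_0\preceq C\left(\frac{x_0}{c(w^{-1}x_0)}+\frac{ww'x_0}{c(w'x_0)}\right).
\]
Thus $\|w\|\lesssim1+\|ww'\|/\|w'\|$. The term $1$ can be absorbed since $c(ww'x_0)\geq c(w'x_0)$.

(4) The four coordinates over $i$ and $i'$ form a quotient representation of $\langle s_i,s_{i'}\rangle$, and by (1) the norm of $w$ can be computed there up to a constant. In singular bases it splits into two planes. On the plane with singular value $\lambda$ the element $s_is_{i'}$ has determinant $1$ and trace $\lambda^2-2$.
\end{proof}

\section{Register Machines}\label{machines}

\subsection{A Reversible Machine}

A \emph{machine} has $R$ registers holding positive integers, and finitely many nodes of the following kinds.
\begin{itemize}
\item An \emph{operation} has one entrance and one exit. It applies one of the maps $n\mapsto2n$, $n\mapsto2n-1$, $n\mapsto n/2$ to a specified register.
\item A \emph{switch} has entrances and exits indexed by $\Z/2$. Control arriving at entrance $i$ leaves by exit $i+n$, where $n$ is the content of a specified register.
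\item The \emph{stop} has one entrance and no exit.
\end{itemize}
Wires join exits to entrances, with at most one wire at each exit and each entrance. One unwired entrance is the \emph{start}. Our runs will never halve an odd number or reach an unwired exit. A passage through one node is a \emph{round}.

A counter with value $c$ is stored as $2^c$, so it can be increased, decreased and tested for zero. A switch merges two wires whenever the parity of a register distinguishes them. Any two wires can be merged by keeping a history, as in \cite{Ben}: first apply $2n$ on one wire and $2n-1$ on the other to a register reserved for this purpose. Thus every counter program can be run on a machine.

By \cite{Min} there is a counter program which takes the code of a Turing machine $T$ as the initial value of a counter and simulates $T$. We arrange that two counters $N_0,N_1$ record the numbers of zeros and ones printed so far, and that the program stops if $T$ halts. Convert it into a machine. Add further registers, among them a counter $N$ and a \emph{ballast} register with initial content $1$, which we number first. On every wire insert a separate copy of the following \emph{pause}:
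\begin{quote}
Double the ballast twice and increase $N$ by one. Then repeat $N$ times: run an empty loop $N_1$ times, and then an empty loop $N_0$ times.
\end{quote}
These loops need no history. To repeat something $c$ times, move $c$ one unit at a time to an auxiliary counter that starts at zero, and afterwards move it back in the same way. The entering and returning wires are distinguished by whether the receiving counter is zero. The nodes of the loops over $N_1$ are called \emph{marked}.

This machine is fixed from now on. Only its initial contents depend on $T$. The \emph{weight} of a round is the content of the ballast when it begins.

\begin{lem}\label{weights}
Suppose that $T$ prints infinitely many digits.
\begin{enumerate}
\item The weight of a round tends to infinity and is negligible compared with the total weight of the earlier rounds. The other registers are negligible compared with the ballast.
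\item The share of the total weight carried by rounds that change the ballast tends to $0$.
\item The share carried by marked rounds has the same lower and upper limits as the running averages of the digits.
\end{enumerate}
\end{lem}

\begin{proof}
Let stage $N$ consist of the $N$th pause and the next node. All but two of its rounds have weight $4^N$, while the other registers are $O(2^N)$. For a constant $C$, the stage consists of $N$ repetitions, each with $CN_1+O(1)$ marked and $CN_0+O(1)$ unmarked rounds, together with $O(N)$ further rounds. This gives (1) and (2).

Since $N_0+N_1\to\infty$, the ratio $N_1/(N_0+N_1)$ changes by $o(1)$ from one stage to the next. The total weights of the stages grow geometrically, and an unfinished repetition has share $O(1/N)$. So at every moment the share in (3) is $N_1/(N_0+N_1)+o(1)$.
\end{proof}

Divide each round into $R$ \emph{steps}, one for each register. A \emph{state} is a pair consisting of an entrance and a register. At step $t$ the machine is in a state $q_t$ and inspects the content $n_t$ of the corresponding register. A state is \emph{arithmetic} if its node is an operation on its register. Then $n_{t+R}$ is the result of this operation on $n_t$ if $q_t$ is arithmetic, and $n_{t+R}=n_t$ otherwise.

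Let $\tau$ be the involution which, for each switch, exchanges the two states formed by its entrances and its specified register. There is a permutation $f$ of the states with
\[
q_{t+1}=f(\tau^{n_t}(q_t)).
\]
Indeed, $f$ passes to the next register, and after the last register it follows the wire from the exit with the same index as the current entrance. This rule is injective where it is defined, and we extend it arbitrarily. We write $q_1$ and $q_{\mathrm{stop}}$ for the states formed by the start and the stop with the first register.

\subsection{Encoding by Half-Turns}

Form a set of vertices consisting of the states, one spare vertex for each arithmetic state, and a root. Extend $\tau$ and $f$ by the identity. We introduce letters which act on the vertices as involutions.
\begin{itemize}
\item The letter $\lt{1}$ acts as $\tau$.
\item For one vertex $q$ in each $\tau$-orbit other than the root, a letter $\lt{d}_q$ exchanges $q$ with the root.
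\item The letters $\lt{0},\lt{b},\lt{e}$ act trivially.
\item Each letter $\lt{a}$ above has a partner $\bar{\lt{a}}$ which acts trivially.
\end{itemize}
We write $\overline{W}$ for the word obtained from $W$ by exchanging all letters with their partners. Joining vertices that are exchanged by a letter produces a tree. Let $p_q$ be the word along the path from the root to $q$.

\begin{lem}\label{marker}
There is a word $\Phi$ in the letters $\lt{1}$, $\lt{d}_q$ and their partners such that both $\Phi$ and $\overline{\Phi}$ lead from each state $q$ to $f(q)$, and neither reads $\lt{1}$ or $\bar{\lt{1}}$ at an arithmetic state on the way.
\end{lem}

\begin{proof}
Some word $\Phi_1$ in the $\lt{d}_q$ exchanges each arithmetic state with its spare vertex and fixes the other vertices. The conjugate of $f$ by $\Phi_1$ fixes the arithmetic states. The letter $\lt{1}$ and the $\lt{d}_q$ with $q$ non-arithmetic generate all permutations of the remaining vertices, so this conjugate is given by a word $\Phi_2$ in these letters. Take $\Phi_1\Phi_2\Phi_1$ and insert the partner of each letter directly after it.
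\end{proof}

Next we represent the letters by matrices. Assign distinct positive even integers $k_{\lt{a}}$ to the unbarred letters, with $k_{\lt{0}}=2$ and $k_{\lt{1}}=4$. Set
\[
S=\mat{1}{-1}{2}{-1},\quad J=\mat{-1}{0}{0}{1},\quad
F_{\lt{a}}=\mat{k_{\lt{a}}+1}{k_{\lt{a}}}{1}{1},\quad F_{\bar{\lt{a}}}=JF_{\lt{a}}.
\]
We identify each letter $\lt{a}$, barred or not, with the involution $F_{\lt{a}}SF_{\lt{a}}^{-1}\in PSL_2(\Z)$. Then $\overline{W}=JWJ$.

The intervals $\Delta_{\lt{a}}=F_{\lt{a}}([0,\infty])\subset\PP^1(\R)$ are pairwise disjoint. Since $S$ maps the negative axis into the positive axis, $\lt{a}$ maps the complement of $\Delta_{\lt{a}}$ into $\Delta_{\lt{a}}$.

A \emph{loop} is a pair $i=(q,\lt{a})$ such that $\lt{a}$ fixes $q$. The corresponding words $p_q\lt{a}$ are reduced, and none is a prefix of another. Hence the intervals $\Delta_i:=p_q(\Delta_{\lt{a}})$ are pairwise disjoint. Let $\Lambda$ be the set of all loops except
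\begin{equation}\label{omitted}
(q_1,\lt{e}),\quad(q_1,\bar{\lt{e}}),\quad(q_{\mathrm{stop}},\lt{b}),\quad(q_{\mathrm{stop}},\bar{\lt{b}}),
\end{equation}
and let $\Gamma$ be the free product on involutions $s_i$, $i\in\Lambda$.

For $i=(q,\lt{a})\in\Lambda$ put $P_i=P_i'=p_qF_{\lt{a}}$, with the following exceptions at arithmetic states $q$:
\begin{align*}
P'_{(q,\lt{1})}&=p_q\lt{1}F_{\lt{0}}&&\text{if the operation is }n\mapsto2n,\\
P'_{(q,\lt{0})}&=p_q\lt{0}F_{\lt{1}}&&\text{if the operation is }n\mapsto2n-1,\\
P_{(q,\lt{1})}&=p_q\lt{1}F_{\lt{0}}&&\text{if the operation is }n\mapsto n/2.
\end{align*}
We make the same exceptions with $\bar{\lt{0}},\bar{\lt{1}}$ in place of $\lt{0},\lt{1}$. In all cases $\det P_i=\det P'_i$, and both matrices map $[0,\infty]$ into $\Delta_i$. We choose their signs so that their four columns lie in one convex cone over $\Delta_i$. Define $\rho,\rho':\Gamma\to PSL_2(\Z)$ by
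\[
\rho(s_i)=P_iSP_i^{-1},\qquad\rho'(s_i)=P_i'SP_i'^{-1}.
\]

Let $[n]$ denote the word $(\lt{10})^{n-1}\lt{1}$, which acts on the vertices as $\tau^n$. Set
\[
W_t=\lt{b}\,[n_t]\,\overline{[n_t]}\,\Phi\,\lt{e}
\]
if step $t$ belongs to an odd-numbered round, and let $W_t$ be the bar of this word otherwise. It leads from $q_t$ to $q_{t+1}$. Let $\gamma_t\in\Gamma$ be the product of the generators attached to the loops traversed on the way, except that when $q_t$ is a halving state we read the word with $n_t/2$ in place of $n_t$. The loops \eqref{omitted} are never traversed.

The substitution $\lt{1}\mapsto\lt{101}$ takes $[n]$ to $[2n]$, and $\lt{0}\mapsto\lt{010}$ takes $[n]$ to $[2n-1]$. By Lemma \ref{marker} no exceptional loop is traversed while reading $\Phi$ or $\overline{\Phi}$. Therefore
\[
\rho(\gamma_t)=p_{q_t}W_t\,p_{q_{t+1}}^{-1},\qquad\rho'(\gamma_t)=p_{q_t}\overline{W_{t+R}}\,p_{q_{t+1}}^{-1}.
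\]
Put $\Pi_t=\gamma_1\cdots\gamma_t$ and
\[
h=p_{q_1}J(W_1\cdots W_R)^{-1}p_{q_1}^{-1}.
\]
This is an integer matrix of determinant $-1$, defined so far up to sign, and it can be computed from $T$. Multiplying the identities above gives, in $PGL_2(\Z)$,
\begin{equation}\label{queue}
\rho(\Pi_t)^{-1}h^{-1}\rho'(\Pi_t)=p_{q_{t+1}}W_{t+1}\cdots W_{t+R}\,J\,p_{q_{t+1}}^{-1}.
\end{equation}

A \emph{string} is an alternating word in $s_{(q,\lt{0})},s_{(q,\lt{1})}$ or in $s_{(q,\bar{\lt{0}})},s_{(q,\bar{\lt{1}})}$, where $q$ is a non-arithmetic state whose register is the ballast. The string and its two generators are \emph{marked} if the node of $q$ is marked.

\begin{lem}\label{infiniteword}
Suppose that $T$ prints infinitely many digits. The $\Pi_t$ converge to an infinite reduced word, whose prefixes $w_k$ of length $k$ have the following properties.
\begin{enumerate}
\item $w_k$ is a concatenation of $o(k)$ strings and $o(k)$ other letters.
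\item The proportion $\varphi_k$ of marked generators in $w_k$ has the same lower and upper limits as the running averages of the digits.
\item If step $t$ ends a round, then for a suitable $k=k(t)\to\infty$ the words $w_k^{-1}\Pi_t$ and $W_{t+1}\cdots W_{t+R}$ have length $o(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{weights} (1), a round of weight $n$ contributes two alternating words of length $2n-1$ and $o(n)$ other letters. Successive long words use disjoint pairs of generators, because successive rounds visit different nodes. So, apart from finitely many rounds, reduction removes from the end of a long word at most as many letters as separate it from its neighbor. This is a negligible fraction. The long words are strings unless the round changes the ballast. All three claims now follow from Lemma \ref{weights}.
\end{proof}

Note that $\varphi_k-\varphi_{k'}\to0$ whenever $k/k'\to1$.

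\section{A Pseudo-effective Ray}\label{ray}

\subsection{The Root System}

Give $M_2(\R)$ the bilinear form $\langle\xi,\eta\rangle=\det(\xi+\eta)-\det\xi-\det\eta$. For column vectors we have
\begin{equation}\label{pairing}
\langle uv^T,u'v'^T\rangle=\det(u,u')\det(v,v'),\qquad\langle I,uv^T\rangle=u\cdot v.
\end{equation}
The matrices
\[
\zeta_1=\mat{1}{1}{1}{0},\qquad\zeta_2=\mat{0}{1}{1}{2}
\]
are orthogonal of square $-2$, and $S\zeta_1=\zeta_2$, $S\zeta_2=-\zeta_1$. The product of the two reflections $\xi\mapsto\xi+\langle\xi,\zeta_\epsilon\rangle\zeta_\epsilon$ is $\xi\mapsto S\xi S^T$.

For $j=(i,\epsilon)\in\Omega=\Lambda\times\{1,2\}$ define the \emph{root} $\zeta_j=P_i\zeta_\epsilon P_i'^T$. Set
\[
a_{jl}=\langle\zeta_j,\zeta_l\rangle,\qquad x(\xi)=(\langle\xi,\zeta_j\rangle)_{j\in\Omega},\qquad x_0=x(I).
\]

\begin{lem}\label{gram}
The matrix $\mathbf{a}$ is admissible, its entries joining different loops are at least $10$, and $x_0$ has positive coordinates.
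\end{lem}

\begin{proof}
A root over $i$ is a sum of at least three matrices $uv^T$, where $u,v$ are non-zero integer vectors in one convex cone over $\Delta_i$. Between cones over disjoint intervals the determinant has constant non-zero sign. So \eqref{pairing} shows that entries joining different loops are at least $9$. Each cone lies in an open quadrant, so $x_0$ is positive.

Modulo $2$ all the $F_{\lt{a}}$ equal one matrix $F$, and all letters equal $FSF^{-1}$. Hence $P_i$ and $P_i'$ are congruent to $F$ or $FS$, and each root is congruent to $F\zeta_1F^T$ or $F\zeta_2F^T$. Thus all entries are even.
\end{proof}

Let $s_i$ act on $M_2(\R)$ as the product of the reflections in the two roots over $i$. Then
\[
w\xi=\pm\rho(w)\,\xi\,\rho'(w)^T,\qquad x(w\xi)=w\,x(\xi).
\]
If $x(\xi)$ is positive, then by Lemma \ref{words} (1) each letter of a reduced word adds positive multiples of roots. Thus
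\begin{equation}\label{addroots}
w\xi-\xi\text{ is a non-negative combination of roots whenever $x(\xi)$ is positive.}
\end{equation}

The block of $\mathbf{a}$ joining the two generators of a string does not depend on $q$ or on the bar. Direct calculation shows that it is the first of the matrices
\[
\mat{34}{28}{68}{62},\qquad\mat{6}{4}{4}{6},
\]
and that $\lt{01}$ has trace $\pm102$. Define $\mathbf{a}'$ by replacing the first matrix by the second for every marked pair. The singular values are $102,2$ and $10,2$ respectively, so we define positive numbers $\ell,\ell',\theta$ by
\[
\cosh\ell=51,\qquad\cosh\ell'=5,\qquad\theta=\frac{\ell-\ell'}{2\ell}.
\]
We write $w*y$ and $\|w\|_*$ for the action of $\Gamma$ defined by $\mathbf{a}'$ and its norm.

Form a matrix indexed by $\Omega\times\{+,-\}$, with entries $(a_{jl}+a'_{jl})/2$ for equal signs and $(a_{jl}-a'_{jl})/2$ for opposite signs. It is admissible, since $\mathbf{a}-\mathbf{a}'$ is non-zero, non-negative and divisible by $4$. Let $Z$ be the variety given by Proposition \ref{cy}, and from now on let $n=\dim Z$. Note that $Z$ does not depend on $T$. For $x,y\in\R^\Omega$ set
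\[
D(x,y)=\sum_j(x_j+y_j)H_{j,+}+\sum_j(x_j-y_j)H_{j,-}.
\]
The product $\sigma_{j,+}\sigma_{j,-}$ acts on $x$ through $\mathbf{a}$ and on $y$ through $\mathbf{a}'$. Hence for integral $x,y$
\begin{equation}\label{invariance}
h^0(Z,D(wx,w*y))=h^0(Z,D(x,y)).
\end{equation}
By the symmetry exchanging the signs, the degree of $D(x,y)$ with respect to $\sum H_{j,\pm}$ is independent of $y$. On the pseudo-effective cone the degree is comparable to the norm, so
\begin{equation}\label{ybound}
|y|\lesssim|x|\asymp\deg D(x,0)\qquad\text{if $D(x,y)$ is pseudo-effective.}
\end{equation}

\subsection{The Limit Ray}

In the rest of this section $T$ prints infinitely many digits. Put $g_k=\rho(w_k)$ and $g_k'=\rho'(w_k)$. Lemmas \ref{words} and \ref{infiniteword} give
\begin{equation}\label{rates}
\|w_k^{\pm1}\|=e^{\ell k+o(k)},\qquad\|w_k^{-1}\|_*=e^{(1-2\theta\varphi_k)\ell k+o(k)}.
\end{equation}

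\begin{lem}\label{limit}
There is a unit vector $u\in\R^2$ and a choice of the sign of $h$ such that $\xi_\infty=uu^Th^T$ and $x_\infty=x(\xi_\infty)$ have the following properties.
\begin{enumerate}
\item $|w_k^{-1}\xi_\infty|\leq e^{-\ell k+o(k)}$, and $|w_k^{-1}\xi|\leq e^{o(k)}|\xi|$ for $\xi\in\xi_\infty^\perp$.
\item $D(x_\infty,0)$ is pseudo-effective. The vector $w_k^{-1}x_\infty$ has the type of the $(k+1)$st letter of the infinite word, and
\[
c(w_k^{-1}x_\infty)\asymp|w_k^{-1}x_\infty|=e^{-\ell k+o(k)}.
\]
\item If $D(x(\xi),y)$ is pseudo-effective, then $\langle\xi,\xi_\infty\rangle\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of a string of length $j$ under $\rho$ or $\rho'$ has norm $\lesssim e^{\ell j/2}$. On the other hand $\|w_k\|\asymp|x(w_kI)|\lesssim\|g_k\|\,\|g'_k\|$. By Lemma \ref{infiniteword} (1) and \eqref{rates}, both $\|g_k\|$ and $\|g_k'\|$ equal $e^{\ell k/2+o(k)}$.

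Choose unit vectors $u_k$ with $|g_k^{-1}u_k|=\|g_k\|^{-1}$. Since $g_k^{-1}g_{k+1}$ is bounded,
\[
|\det(u_k,u_{k+1})|=|\det(g_k^{-1}u_k,g_k^{-1}u_{k+1})|\leq e^{-\ell k+o(k)}.
\]
So up to sign the $u_k$ converge at this rate to a unit vector $u$, and $|g_k^{-1}u|\leq e^{-\ell k/2+o(k)}$. The same argument gives a unit vector $v$ for the $g'_k$.

Let $t$ run through the ends of the rounds. By \eqref{queue} and Lemma \ref{infiniteword} (3), both $\rho(\Pi_t)^{-1}u$ and $\rho(\Pi_t)^{-1}h^{-1}v$ tend to zero. Their determinant is constant, so $v$ is proportional to $hu$. Thus $\xi_\infty$ is a multiple of $uv^T$. By \eqref{pairing}, $\xi_\infty^\perp$ is spanned by the matrices $uv'^T$ and $u'v^T$. This proves (1).

Let $u^\perp$ and $v^\perp$ be unit vectors perpendicular to $u$ and $v$. We have $|g_k^Tu^\perp|=|g_k^{-1}u|$, and similarly for $v$. Expanding $w_kI=\pm g_kg_k'^T$ in these bases gives
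\[
w_kI=\lambda_k\xi_\infty+O(e^{o(k)}).
\]
Since $|x(w_kI)|=e^{\ell k+o(k)}$, we have $x_\infty\neq0$ and $|\lambda_k|=e^{\ell k+o(k)}$. Choose the sign of $h$ so that $\lambda_k>0$ infinitely often. Then $\xi_\infty$ is a limit of positive multiples of the $w_lI$, so $D(x_\infty,0)$ is pseudo-effective. Apply Lemma \ref{words} (1) to $w_k^{-1}w_l$ and pass to the limit in $l$. This gives (2), where the lower bound on the norm follows from $|x_\infty|\leq\|w_k\|\,|w_k^{-1}x_\infty|$.

By \eqref{addroots} we have $\langle I,w_lI\rangle>0$, so $\langle I,\xi_\infty\rangle\geq0$. Equality would contradict (1) and \eqref{rates}. For $\xi$ as in (3), we can therefore write $\xi=\lambda I+\xi'$ with $\xi'\in\xi_\infty^\perp$, and we must show $\lambda\geq0$. Applying $w_k^{-1}$ and taking degrees,
\[
0\leq\lambda\deg D(w_k^{-1}x_0,0)+O(e^{o(k)}).
\]
The degree on the right is $e^{\ell k+o(k)}$ by \eqref{ybound}, so $\lambda\geq0$.
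\end{proof}

\subsection{Counting Sections}

Fix an integer $d\geq2$ and let $Y'=Z\times E^2\times\PP^{d-1}$. For $(Q,b)\in\Sym_2(\Z)\oplus\Z$ set
\begin{align*}
M'(Q,b)&=D(x(Qh^T),bx_0)\boxtimes L_Q\boxtimes\OO(b),\\
A'&=D(x_0,0)\boxtimes L_I\boxtimes\OO(1).
\end{align*}
For large real $\mu$ put $\varphi(\mu)=\varphi_{\lfloor(\log\mu)/2\ell\rfloor}$ and
\[
\psi(\mu)=\frac{n+5}{2}+d\,\theta\,\varphi(\mu).
\]

\begin{prop}\label{count}
The following estimates hold as $\mu\to\infty$.
\begin{enumerate}
\item Uniformly in the integer $j\geq1$,
\[
\sum_{\tr Q\leq j\mu,\ b\in\Z}h^0(M'(Q,b)+jA')\leq j^{\dim Y'+4}\mu^{\psi(\mu)+o(1)},
\]
and the non-zero terms have $|Q|+|b|\lesssim j\mu$.
\item Fix an integer $m_1\geq1$. For each sufficiently large fixed $j$,
\[
\sum h^0(M'(Q,b)+jA')\geq\mu^{\psi(\mu)-o(1)},
\]
where the sum is over the $(Q,b)$ divisible by $m_1$ with $0\leq\tr Q\leq\mu$.
\end{enumerate}
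\end{prop}

\begin{proof}
Let $\left(\begin{smallmatrix}t_1&t_2\\t_2&t_3\end{smallmatrix}\right)$ be the matrix of $Q$ in the basis $u,u^\perp$. Then $Qh^T=t_1\xi_\infty+t_2\xi_2+t_3\xi_3$ for fixed matrices $\xi_2\in\xi_\infty^\perp$ and $\xi_3$. Since $\det h=-1$,
\begin{equation}\label{sign}
\langle Qh^T,\xi_\infty\rangle=-t_3.
\end{equation}

(1) Consider a non-zero term. The factor $E^2$ shows that $Q+jI$ is positive semidefinite, so $t_1,t_3\geq-j$. Lemma \ref{limit} (3), applied to $Qh^T+jI$, shows that $t_3\lesssim j$. Hence
\[
|t_1|\lesssim j\mu,\qquad|t_2|\lesssim j\mu^{1/2},\qquad|t_3|\lesssim j.
\]
Let $k=\lfloor(\log\mu)/2\ell\rfloor$. Lemma \ref{limit} (1) and \eqref{rates} give
\[
|w_k^{-1}x(Qh^T+jI)|\leq j\mu^{1/2+o(1)}.
\]
By \eqref{invariance} and \eqref{ybound} the same bound holds for $|b|\,|w_k^{-1}*x_0|$. So $|b|\leq j\mu^{\theta\varphi(\mu)+o(1)}$ by \eqref{rates}. There are thus at most $j^4\mu^{3/2+\theta\varphi(\mu)+o(1)}$ non-zero terms.

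In each of them, $Z$ contributes at most $(j\mu^{1/2+o(1)})^n$ by \eqref{invariance}. The surface $E^2$ contributes at most $\det(Q+2jI)\lesssim j^2\mu$, and $\PP^{d-1}$ contributes at most $(j\mu^{\theta\varphi(\mu)+o(1)})^{d-1}$. The product of these bounds is the one claimed.

(2) Set $c_k=c(w_k^{-1}x_0)$ and $\mu_k=c_k/c(w_k^{-1}x_\infty)$. Then $\mu_k=e^{2\ell k+o(k)}$ and $c_k=\mu_k^{1/2+o(1)}$. The vectors $w_k^{-1}x_0$ and $w_k^{-1}x_\infty$ have different types. By Lemma \ref{words} (2), every coordinate of $w_k^{-1}(\mu_kx_\infty+x_0)$ is at least $c_k$.

Moreover $\mu_k|w_k^{-1}x_\infty|$ and $|w_k^{-1}x(\xi_3)|$ are $\lesssim c_k$, while $|w_k^{-1}x(\xi_2)|\leq e^{o(k)}$. So there is a small constant $\epsilon>0$ and a sequence $\epsilon_k\to0^+$ with the following property. If $j\geq6$, $k$ is large and
\[
|t_1-j\mu_k|\leq\epsilon j\mu_k,\qquad|t_2|\leq\mu_k^{1/2-\epsilon_k},\qquad|t_3|\leq\epsilon j,
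\]
then every coordinate of $w_k^{-1}x(Qh^T+jI)$ is at least $2c_k$, and $Q+jI$ is positive definite with determinant $\gtrsim\mu_k$. Once $\epsilon j$ is large compared with $m_1$, this box contains $\mu_k^{3/2-o(1)}$ matrices $Q$ divisible by $m_1$.

Let $b$ be any multiple of $m_1$ with
\[
0\leq b\leq c_k/|w_k^{-1}*x_0|_\infty=\mu_k^{\theta\varphi_k+o(1)}.
\]
After applying $w_k^{-1}$, the divisor on $Z$ has all its coefficients at least $c_k$. So it has $\gtrsim c_k^n$ independent sections. Summing over $Q$ and $b$ gives at least $\mu_k^{(n+5)/2+d\theta\varphi_k-o(1)}$. We conclude by taking the largest $k$ with $2j\mu_k\leq\mu$.
\end{proof}

\section{The Numerical Dimension}\label{numdim}

Proposition \ref{count} produces large exponents. To bring them down we use a blown-up abelian variety to impose the constraint $\mu\lesssim m^{1/r}$.

Fix an odd integer $r\geq3$ and let $\mathfrak{o}$ be the ring of integers of $\mathbb{Q}(2^{1/r})$. We have $\mathfrak{o}\otimes\R=\R\times\mathbb{C}^{(r-1)/2}$; write $z=(z_0,z_1,\ldots)$ and $z_\infty=(1,0,\ldots,0)$. After choosing a basis of $\mathfrak{o}$, each $z\in\mathfrak{o}$ gives a matrix $Q_z\in\Sym_r(\Z)$, that of the form
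\[
y\mapsto\Tr(zy^2)=z_0y_0^2+2\sum_{i\geq1}\mathrm{Re}(z_iy_i^2).
\]

\begin{lem}\label{field}
Let $m$ and $j$ be positive integers and suppose $\Tr z=jm$.
\begin{enumerate}
\item If $L_{Q_z+jI}$ is effective, then $|z-jmz_\infty|\lesssim j$ and $h^0(L_{Q_z+jI})\lesssim j^rm$. Its non-zero sections vanish at the origin to order $\lesssim jm^{1/r}$.
\item Fix $C>0$. For each sufficiently large fixed $j'$, every $z'\in\mathfrak{o}$ with $|z'-mz_\infty|\leq C$ has $h^0(L_{Q_{z'}+j'I})\gtrsim m$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\mathrm{Re}(z_iy_i^2)$ has eigenvalues $\pm|z_i|$. So semidefiniteness of $Q_z+jI$ forces $|z_i|\lesssim j$ for $i\geq1$, and then $z_0=jm+O(j)$. Since $Q_{z_\infty}$ is semidefinite of rank one, both estimates for $h^0$ follow by taking determinants.

By Dirichlet's unit theorem there is a unit $\eta$ with $|\eta_0|^2\asymp m^{1/r-1}$ and $|\eta_i|^2\asymp m^{1/r}$ for $i\geq1$. It defines an automorphism of $E^r$ which fixes the origin and transforms $Q_z+jI$ into a matrix of norm $\lesssim jm^{1/r}$. The multiplicity of an effective divisor at a point is at most its degree in a fixed projective embedding. This proves the remaining claim.
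\end{proof}

Let $B\to E^r$ be the blow-up of the origin, with exceptional divisor $G$. Put $Y=B\times Y'\times\PP^{\nu-1}$. For $\chi=(z,Q,b)$ in the lattice $\mathcal{N}=\mathfrak{o}\oplus\Sym_2(\Z)\oplus\Z$, set $\deg\chi=\Tr z$ and
\begin{align*}
M(\chi)&=(L_{Q_z}-(\tr Q)G)\boxtimes M'(Q,b)\boxtimes\OO(\Tr z),\\
A_Y&=L_I\boxtimes A'\boxtimes\OO(1).
\end{align*}
The map $M$ is additive and $A_Y$ is big and nef. For $\chi_\infty=(z_\infty,0,0)$, the real class $M(\chi_\infty)$ is nef of numerical dimension $\nu$.

Choose a rational simplex in the hyperplane $\{\deg=1\}$ with $\chi_\infty$ in its interior, and clear denominators. This gives linearly independent $\chi_1,\ldots,\chi_{r+4}\in\mathcal{N}$ of a common degree $m_0$, with
\[
m_0\chi_\infty=\sum\lambda_i\chi_i,\qquad\lambda_i>0,\qquad\sum\lambda_i=1.
\]
They generate a subgroup containing $m_1\mathcal{N}$ for some $m_1\geq1$. Define
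\[
\pi:X=\PP_Y\Big(\bigoplus_iM(\chi_i)\Big)\to Y,\qquad L=\OO_X(1).
\]

\begin{prop}\label{example}
The Cartier divisor $L$ is pseudo-effective, $P_\sigma(L)$ is nef, and $\nu(L)=\nu$. For every sufficiently ample $A$, both $h^0(X,mL+A)$ and $\vol(mL+A)$ equal
\[
m^{\,\nu+\psi(m^{1/r})/r+o(1)}.
\]
\end{prop}

\begin{proof}
Write $\kappa(m)=\nu+\psi(m^{1/r})/r$. Let $X_i\sim L-\pi^*M(\chi_i)$ be the coordinate divisors. Then
\begin{equation}\label{zariski}
L\equiv m_0\pi^*M(\chi_\infty)+\sum\lambda_iX_i,
\end{equation}
so $L$ is pseudo-effective. We also have
\begin{equation}\label{sum}
H^0(X,mL+j\pi^*A_Y)=\bigoplus_\chi H^0(Y,M(\chi)+jA_Y),
\end{equation}
where $\chi=\sum k_i\chi_i$ with $k_i\geq0$ and $\sum k_i=m$. The sections in this summand vanish to order $k_i$ along $X_i$.

\emph{The upper bound.} Apply \eqref{sum} with $jm$ in place of $m$. By Lemma \ref{field} (1), only $O(j^{r-1})$ values of $z$ contribute. For each of them, $B$ contributes $O(j^rm)$ and forces $\tr Q\lesssim jm^{1/r}$. The factor $\PP^{\nu-1}$ contributes $O((jm)^{\nu-1})$. Proposition \ref{count} (1) now gives
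\[
h^0(X,j(mL+\pi^*A_Y))\leq j^{\dim X}m^{\kappa(m)+o(1)},
\]
so $\vol(mL+\pi^*A_Y)\leq m^{\kappa(m)+o(1)}$. For large $C$ the divisor $L+C\pi^*A_Y$ is big, so a multiple of it exceeds any given ample divisor. By homogeneity the same bound holds for $\vol(mL+A)$.

\emph{The lower bound.} Suppose that $m$ is divisible by $rm_1$. The elements of $m_1\mathfrak{o}$ with trace $mm_0$ form a translate of a fixed lattice of rank $r-1$, so one of them, $z$, is within $O(1)$ of $mm_0z_\infty$. Fix a large $j$. Vanishing to order $s$ at the origin imposes at most $s^r$ conditions. So by Lemma \ref{field} (2) there is an $\epsilon>0$ with
\[
h^0(B,L_{Q_z+jI}-sG)\gtrsim m\qquad\text{for }0\leq s\leq\epsilon m^{1/r}.
\]
Apply Proposition \ref{count} (2) with $\mu=\epsilon m^{1/r}$. The resulting $\chi=(z,Q,b)$ lie in $m_1\mathcal{N}$, have degree $mm_0$, and are within $O(m^{1/r})$ of $mm_0\chi_\infty$. For large $m$ they therefore occur in \eqref{sum}, and
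\[
h^0(X,mL+j\pi^*A_Y)\geq m^{\kappa(m)-o(1)}.
\]
If $A$ is so ample that $A+iL-j\pi^*A_Y$ is effective for $0\leq i<rm_1$, the same bound holds for $h^0(X,mL+A)$ and all large $m$. By \eqref{cp}, the two bounds determine the growth of both the sections and the volume.

\emph{The positive part.} By Lemma \ref{field} (1) and Proposition \ref{count} (1), each $\chi$ contributing to $j(mL+\pi^*A_Y)$ is within $O(jm^{1/r})$ of $jmm_0\chi_\infty$. So every section of this big divisor vanishes along $X_i$ to order at least $j(m\lambda_i-O(m^{1/r}))$. Since $A_Y$ is nef, it follows that $\sigma_{X_i}(L)\geq\lambda_i$. The first term in \eqref{zariski} is nef, so it is the class of $P_\sigma(L)$. Positive products are unchanged on passing to $P_\sigma$ by \cite{Leh} Proposition 4.13. Thus $\nu(L)=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Recall that $n$ and $\theta$ do not depend on $T$. Choose first $r$ and then $d$ so large that
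\[
a=\frac{r(\alpha-\nu)-(n+5)/2}{d\theta},\qquad b=\frac{r(\beta-\nu)-(n+5)/2}{d\theta}
\]
lie in $(0,1)$. Since $\theta$ is a positive computable number, $a$ is liminf-computable and $b$ is limsup-computable. Let $T$ print the sequence given by Lemma \ref{density}. By Lemma \ref{infiniteword} (2), $\varphi_k$ has lower limit $a$ and upper limit $b$. The exponent in Proposition \ref{example} then has lower limit $\alpha$ and upper limit $\beta$.
\end{proof}

Corollary \ref{values} follows by taking one of $\alpha,\beta$ to be rational, or by taking $\alpha=\beta$. Our examples always carry the positive term $(n+5)/2r$, so they cannot settle the remaining case.

\begin{ques}\label{edge}
Is there a Cartier divisor with $\nu(L)=\kl(L)<\ku(L)$?
\end{ques}

\section{Undecidability}\label{undecsection}

We now use the four loops omitted in \eqref{omitted}. Their intervals are disjoint from every $\Delta_i$ with $i\in\Lambda$. By \eqref{pairing}, if $u,v$ are non-zero vectors in one convex cone over such an interval, then $x(uv^T)$ is positive and $D(x(uv^T),0)$ is ample.

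\begin{proof}[Proof of Theorem \ref{undecidable}]
Take $Y=Z\times E^2$. Fix $Q_0,Q_1,Q_2\in\Sym_2(\Z)$ spanning a cone that contains all positive semidefinite matrices. Given $T$, set
\[
M_i=D(x(Q_ih^T),0)\boxtimes L_{Q_i},
\]
and let $L_T$ be the bundle $\OO(1)$ on $\PP_Y(M_0\oplus M_1\oplus M_2)$. By \cite{Laz} Lemma 2.3.2, $L_T$ is big exactly when a non-negative combination of the $M_i$ is big. As bigness is an open condition, this happens exactly when $D(x(Qh^T),0)$ is big for some real positive semidefinite $Q$, which can then be taken positive definite.

We first fix the sign of $h$ by a computable rule. The word $W_1\cdots W_R$ reduces to a word beginning with $\lt{b}$ and ending with $\lt{e}$, since these two letters alternate and so cannot cancel. Hence $h$ maps $\Delta_-:=p_{q_1}(\Delta_{\bar{\lt{e}}})$ into itself. Choose an integer vector $u_-$ over $\Delta_-$, and choose the sign of $h$ so that $u_-$ and $-hu_-$ lie in the same convex cone over $\Delta_-$. Then $\xi_-=-u_-u_-^Th^T$ has $x(\xi_-)$ positive. In particular, the opposite sign would make $L_T$ big.

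Suppose that $T$ prints infinitely many digits. With the sign of Lemma \ref{limit}, part (3) of that lemma and \eqref{sign} show that $D(x(Qh^T),0)$ is not pseudo-effective for any positive definite $Q$. So that sign is the one just chosen, and $L_T$ is not big. It is pseudo-effective, by Lemma \ref{limit} (2) and the analogue of \eqref{zariski} for $Q=uu^T$.

Suppose instead that $T$ halts, so that $q_{t+1}=q_{\mathrm{stop}}$ for some $t$. The final contents of the registers define $W_{t+1},\ldots,W_{t+R}$. Let $\lt{a}\in\{\lt{b},\bar{\lt{b}}\}$ be the first letter of $W_{t+1}$. The right side of \eqref{queue} maps $\Delta_+:=p_{q_{\mathrm{stop}}}(\Delta_{\lt{a}})$ into itself. Take $v'$ over $\Delta_+$, and let $u'$ be its image under this matrix, with the sign that puts it in the same convex cone. Then $x(u'v'^T)$ is positive. By \eqref{queue},
\[
\xi_+:=\Pi_t(u'v'^T)=\pm u_+u_+^Th^T,\qquad\text{where }u_+=\rho(\Pi_t)u',
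\]
and $D(x(\xi_+),0)$ is big by \eqref{invariance}. Since $\Delta_+$ and $\Delta_-$ are disjoint, \eqref{pairing} and \eqref{addroots} give $\langle\xi_+,\xi_-\rangle>0$. But $\langle u_+u_+^Th^T,\xi_-\rangle=\det(u_+,u_-)^2\geq0$. So the sign in the formula for $\xi_+$ is $+$, and $L_T$ is big.

Any Turing machine can be modified to print a zero at each step. Then $L_T$ is pseudo-effective, and it is big if and only if $T$ halts. This proves the first statement. Each of the seven quantities in \cite{Leh} Theorem 1.1 equals $\dim X$ exactly when the divisor is big, so none of them is computable.

Finally, take $\nu=1$ and fix $r,d$ with $(n+5)/2r<1<d\theta/r$. Given a Turing machine, let $T$ print a zero for each of its steps, and print ones forever if it halts. Since the sign of $h$ is computable, so is the pair $(X,L)$ of Proposition \ref{example}. Its exponent lies in $(1,2)$ if the given machine runs forever, and exceeds $2$ if it halts. In the first case the integers (1), (2) and (5) all equal $1$. In the second, (1) and (2) are at least $2$, while (5) equals $1$.
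\end{proof}

\end{document}
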